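\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newenvironment{duplicate}[1]{\par\medskip\noindent\textbf{Theorem~\ref{#1}.}\itshape}{\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Eq}{\operatorname{Eq}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}

\title[Profinite flexibility of closed hyperbolic 4-manifolds]{Right-angled Coxeter groups and profinite flexibility of closed hyperbolic $4$-manifolds}
\author{Claude}
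\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are closed hyperbolic $4$-manifolds whose fundamental groups are not profinitely rigid. Each of these groups contains infinitely many pairwise non-isomorphic finitely generated subgroups with the same profinite completion as the whole group. No proper subgroup of this kind exists in dimensions two and three. The manifolds are finite covers of the right-angled $120$-cell. Along the way we use recursively inseparable sets to show that the Platonov--Tavgen' construction can be pulled back along any epimorphism onto a product of two free groups whose equaliser is finitely generated. This also yields a word-hyperbolic right-angled Coxeter group which is not profinitely rigid.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated residually finite group with profinite completion $\widehat G$. Its \emph{genus} consists of the isomorphism classes of finitely generated residually finite groups $H$ with $\widehat H\cong\widehat G$. One calls $G$ \emph{profinitely rigid} when the genus is a single class, and \emph{profinitely flexible} otherwise. A \emph{Grothendieck subgroup} of $G$ is a finitely generated proper subgroup $P$ for which the inclusion induces an isomorphism $\widehat P\to\widehat G$. A group without such subgroups is \emph{Grothendieck rigid}.

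For real hyperbolic lattices of low dimension all the evidence points to rigidity. Surface groups are Grothendieck rigid because their finitely generated subgroups are separable, and Long--Reid \cite{LR11} proved the same rigidity for hyperbolic $3$-manifolds of finite volume. Bridson--McReynolds--Reid--Spitler \cite{BMRS20,BMRS21} found Kleinian and Fuchsian groups which are profinitely rigid. Xu \cite{Xu26} recently showed that lattices in $\mathrm{PSL}_2(\mathbb C)$ are distinguished from one another by their finite quotients, and Bridson and Reid conjecture that all of them are profinitely rigid.

Flexibility has had other sources. Platonov--Tavgen' \cite{PT86} found Grothendieck subgroups in a product of two free groups, and their method was developed by Bass--Lubotzky \cite{BL00} and Bridson--Grunewald \cite{BG04}. It needs either a direct product or a finitely generated normal subgroup with an exotic quotient, as provided by the Rips construction. Stover \cite{Sto19} obtained flexible lattices in $\mathrm{PU}(n,1)$ by conjugating Shimura varieties. Among Coxeter groups, Corson--Hughes--M\"oller--Varghese \cite{CHMV} showed that right-angled Coxeter groups (RACGs) are determined by their finite quotients within the class of Coxeter groups, and that some RACGs have infinite genus; see \cite{HMV25} for later work. Their flexible examples all contain a product of two non-abelian free groups. None of these constructions is known to apply to a closed real hyperbolic manifold.

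\begin{question}\label{q:main}
Is every cocompact lattice in $\Isom(\HH^n)$ profinitely rigid? Is every such lattice Grothendieck rigid?
\end{question}

Our main result answers both parts in the negative, in the first dimension not covered by the work above.

\begin{duplicate}{thm:main}
Let $W<\Isom(\HH^4)$ be the reflection group of the compact right-angled $120$-cell. Then $W$ has a torsion-free subgroup $G$ of finite index such that every finite index subgroup of $G$ contains infinitely many pairwise non-isomorphic Grothendieck subgroups.
\end{duplicate}

\begin{corollary}
There is a closed hyperbolic $4$-manifold $M$ such that the fundamental group of $M$, and of each of its finite covers, has infinite genus.
\end{corollary}

The theorem rests on a criterion which makes no reference to geometry. For homomorphisms $\lambda,\rho\colon G\to F$ write $\Eq(\lambda,\rho)=\{g\in G\mid\lambda(g)=\rho(g)\}$ for their \emph{equaliser}.

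\begin{duplicate}{thm:criterion}
Let $G$ be a finitely presented subgroup of $\GL_d(\Z)$ and let $F$ be a non-abelian free group. Suppose that $(\lambda,\rho)\colon G\to F\times F$ is an epimorphism and that $\Eq(\lambda,\rho)$ is finitely generated. Then every finite index subgroup of $G$ contains infinitely many pairwise non-isomorphic Grothendieck subgroups.
\end{duplicate}

The case $G=F\times F$ recovers the fact that $F_2\times F_2$ has infinite genus \cite{CHMV}. The point of the criterion is that word-hyperbolic groups can satisfy it. A variant applies directly to a Coxeter group.

\begin{duplicate}{thm:racg}
There is a word-hyperbolic RACG which is neither Grothendieck rigid nor profinitely rigid.
\end{duplicate}

Our Grothendieck subgroups are preimages of Mihailova's fibre products \cite{Mih58} over a quotient $Q$ of $F$. The argument of Platonov--Tavgen' uses that the two factors of $F\times F$ commute, and this is lost in $G$. We replace it with an argument from computability. A finite quotient of the preimage which does not come from $G$ produces a non-trivial decidable subset of $Q$. Following a construction of Miller \cite{Mil81}, we choose $Q$ so that no such subset exists.

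It remains to find a finitely generated equaliser in a cocompact lattice. We define $\rho$ by colouring fifteen facets of the $120$-cell. We define $\lambda$ using totally geodesic hypersurfaces transverse to the tessellation, and we arrange for it to vary very slowly. Finite generation is then proved by Morse theory, in the tradition of Bestvina--Brady \cite{BB97} and Jankiewicz--Norin--Wise \cite{JNW21}, with a tree in place of the real line. The way in which connectivity spreads from one reflection to the next is modelled on Popa's wq-normality \cite{Pop06}.

We have to pass to a finite cover, and the subgroups we construct are not finitely presented. So the question from \cite{CHMV} about rigidity among finitely presented groups is not settled here, and neither is the following.

\begin{question}
Is the reflection group of the $120$-cell itself profinitely flexible? Are there profinitely flexible cocompact lattices in $\Isom(\HH^n)$ for every $n\geq4$?
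\end{question}

\subsection*{Structure of the paper}
Section~\ref{sec:cox} collects what we need about RACGs and separability. Section~\ref{sec:flex} contains the proofs of Theorems~\ref{thm:criterion} and~\ref{thm:racg}. In Section~\ref{sec:free} we construct a free quotient of a finite index subgroup of $W$ onto which many prescribed subgroups surject. Section~\ref{sec:morse} turns such a quotient, together with a suitable colouring, into a finitely generated equaliser. In Section~\ref{sec:120} we give the colouring and deduce Theorem~\ref{thm:main}.

\section{Coxeter groups and separability}\label{sec:cox}

The RACG $W_\Gamma$ on a finite simplicial graph $\Gamma$ with vertex set $V$ is generated by $V$, subject to the relations that each generator is an involution and that adjacent generators commute. Its Cayley graph has the edges $\{x,xs\}$ for $x\in W_\Gamma$ and $s\in V$. The group $W_\Gamma$ is linear over $\Z$, and it is word-hyperbolic if and only if $\Gamma$ has no induced $4$-cycle \cite{Dav08}. It is virtually the fundamental group of a compact special cube complex \cite{HW08}.

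Call a set of three vertices of $\Gamma$ a \emph{wide triple} if it spans at most one edge. A wide triple generates $C_2*C_2*C_2$ or $C_2*(C_2\times C_2)$. We write $\calc(\Gamma)$ for the finite set of subgroups generated by wide triples.

The reflection group $W$ of the right-angled $120$-cell is the RACG on the $1$-skeleton of the $600$-cell. It is a cocompact arithmetic lattice over $k=\mathbb Q(\sqrt5)$; see \cite{ALR01}. Thus there is a quadratic form $q$ on $k^5$, of signature $(4,1)$ at the given real place and definite at the other, such that $W$ is a group of integral isometries of $q$ generated by reflections in vectors of $k^5$. If $v\in k^5$ and $q(v)>0$, then the $W$-translates of the hyperplane $v^\perp\subset\HH^4$ form a locally finite family, and the stabiliser of each acts on it cocompactly.

We use two results about finite quotients. The first combines the separability of quasiconvex subgroups \cite{HW08} with a theorem of Minasyan \cite{Min06}.

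\begin{thm}\label{thm:sep}
In a word-hyperbolic RACG, the product of two quasiconvex subgroups is closed in the profinite topology.
\end{thm}

\begin{thm}[Haglund--Wise]\label{thm:HW}
Let $G$ be a word-hyperbolic virtually compact special group with quasiconvex subgroups $B_1,\dots,B_m$. Let $x\in G$ have infinite order, and suppose that no non-trivial power of $x$ is conjugate into any $B_i$. Then there are a finite index subgroup $G'\leqslant G$ and a homomorphism $G'\to\Z$ which is non-trivial on $G'\cap\langle x\rangle$ and trivial on $G'\cap gB_ig^{-1}$ for all $g\in G$ and all $i$.
\end{thm}

This is the theorem on trivial wall projections in \cite[\S5]{HW12}, together with the fact that wall projections control the canonical retraction \cite[\S3]{HW12}; see also \cite{She23}. The homomorphism is the canonical retraction onto a finite index subgroup of $\langle x\rangle$. A trivial wall projection stays trivial in finite covers, so the $B_i$ can be treated simultaneously.

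\section{Grothendieck pairs and flexibility}\label{sec:flex}

\subsection{Groups without decidable subsets}

A subset of a finitely generated group $Q$ is \emph{decidable} if the words representing its elements form a recursive set. We call $Q$ \emph{inseparable} if its only decidable subsets are $\emptyset$ and $Q$. Subgroups of finite index are decidable. Hence an inseparable group has no non-trivial finite quotients, and in particular it is perfect.

The next lemma adapts the construction of \cite{Mil81}.

\begin{lemma}\label{lem:Q}
There are a recursively enumerable, non-recursive set $I\subset\mathbb N$ and a computable sequence of finite two-generator presentations of groups $Q_n$ with the following properties.
\begin{enumerate}
\item $Q_n$ is trivial if and only if $n\in I$.
\item $Q_n$ is inseparable and $H_2(Q_n;\Z)=0$.
\item $Q_n$ is generated by finitely many involutions.
\end{enumerate}
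\end{lemma}

\begin{proof}
Choose disjoint recursively enumerable sets $I_0,I_1\subset\mathbb N$ such that no recursive set contains $I_0$ and misses $I_1$. Their union $I$ is not recursive. Let
\[
U=\langle u,u_0,u_1,\ldots\mid u^2=1,\ u_m=1\ (m\in I_0),\ u_m=u\ (m\in I_1)\rangle .
\]
This is the free product of $\langle u\rangle\cong C_2$ and the free group on the $u_m$ with $m\notin I$. So $w_n=[u,u_n]$ is trivial if and only if $n\in I$. The Higman--Neumann--Neumann construction embeds $U$ in a recursively presented two-generator group, with $u_m$ represented by a word computable from $m$. That group embeds in a finitely presented acyclic group $A$, by \cite{BDM83}.

The Adian--Rabin construction, in the form of \cite[Lemma~3.6]{Mil92}, computes from $n$ a finite presentation of a two-generator group $L_n$ with a homomorphism $A\to L_n$. The group $L_n$ is normally generated by $w_n$, and $A\to L_n$ is injective if $w_n\neq1$. Since $w_n$ is a commutator, $L_n$ is perfect. Let $Q_n$ be its universal central extension. Then $Q_n$ is perfect, $H_2(Q_n;\Z)=0$, and a finite presentation of $Q_n$ on two generators can be computed \cite[\S3]{Bri11}. Item (1) is now clear.

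Since $A$ is acyclic, $A\to L_n$ lifts to $A\to Q_n$. The image of $u$ normally generates $Q_n$ modulo its centre. As $Q_n$ is perfect, it normally generates $Q_n$. This proves (3).

For $x,y\in Q_n$ write $x\approx y$ if every decidable subset contains both or neither. Left and right translates of decidable subsets are decidable, so $\approx$ is a congruence. If a decidable subset $S$ contained $1$ but not $u$, then $\{m\mid u_m\in S\}$ would be a recursive set containing $I_0$ and missing $I_1$. Hence $1\approx u$. So all elements are congruent, and $Q_n$ is inseparable.
\end{proof}

\subsection{From equalisers to Grothendieck subgroups}

\begin{prop}\label{prop:iso}
Let $G$ be finitely presented, let $Q$ be inseparable with $H_2(Q;\Z)=0$, and let $(\alpha,\beta)\colon G\to Q\times Q$ be an epimorphism. If $P=\Eq(\alpha,\beta)$ is finitely generated, then $\widehat P\to\widehat G$ is an isomorphism.
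\end{prop}

\begin{proof}
Let $N\leqslant P$ be the kernel of $(\alpha,\beta)$. Since $G/N$ has no non-trivial finite quotients, $N$ is dense in $\widehat G$, and so is $P$. For injectivity, fix a normal subgroup $P_1$ of finite index in $P$. We must find a finite index subgroup $G_1\leqslant G$ with $P\cap G_1\leqslant P_1$.

We first show that $N_1=N\cap P_1$ is normal in $G$. Fix $m\in N_1$ and put
\[
S=\{g\in G\mid gmg^{-1}\in P_1\}.
\]
This set is decidable. Indeed, $gmg^{-1}$ is known to lie in $P$. We can therefore search for an expression of it as a word in the generators of $P$, and then evaluate that word in the finite group $P/P_1$.

The set $S$ is a union of cosets $Pg$, and these cosets are the fibres of the surjection $\theta\colon G\to Q$, $\theta(g)=\alpha(g)^{-1}\beta(g)$. From a word representing $y\in Q$ we can compute $g\in G$ with $(\alpha(g),\beta(g))=(1,y)$, and then $y\in\theta(S)$ if and only if $g\in S$. So $\theta(S)$ is a non-empty decidable subset of $Q$. Hence $\theta(S)=Q$ and $S=G$, which shows that $N_1$ is normal.

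Now $G/N_1$ is an extension of $Q\times Q$ by the finite group $N/N_1$. The centraliser of $N/N_1$ has finite index, so it maps onto $Q\times Q$, with finite central kernel. This central extension splits because $H_1(Q\times Q;\Z)=H_2(Q\times Q;\Z)=0$. Thus there is a finite index subgroup $G_1\geqslant N_1$ of $G$ such that $G_1/N_1$ maps isomorphically onto $Q\times Q$. The group $(P\cap G_1)/N_1$ is isomorphic to the diagonal copy of $Q$, so its image in $P/P_1$ is trivial.
\end{proof}

\begin{corollary}\label{cor:pair}
Let $G$ be finitely presented, let $F$ be virtually free, and let $\pi=(\lambda,\rho)\colon G\to F\times F$ be an epimorphism with finitely generated equaliser $E$. Let $\varphi\colon F\to Q$ be an epimorphism onto a non-trivial finitely presented inseparable group with $H_2(Q;\Z)=0$. Then $P=\Eq(\varphi\lambda,\varphi\rho)$ is a Grothendieck subgroup of $G$, and $P$ is not finitely presented.
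\end{corollary}

\begin{proof}
Let $r_1,\dots,r_m$ normally generate $\ker\varphi$. The fibre product $\pi(P)$ is generated by the diagonal of $F\times F$ and the elements $(r_i,1)$. So $P$ is generated by $E$ and one preimage of each $(r_i,1)$. It is a proper subgroup because $Q\neq1$, and Proposition~\ref{prop:iso} applies.

Since $E$ is finitely generated and $E/\ker\pi\cong F$ is finitely presented, $\ker\pi$ is the normal closure in $E$, and hence in $P$, of a finite set. So if $P$ were finitely presented, then $\pi(P)$ would be too. Let $F'\leqslant F$ be a free subgroup of finite index. Then $\varphi(F')=Q$, and the fibre product of $F'\to Q$ has finite index in $\pi(P)$. The group $Q$ is infinite and not free, so this fibre product is not finitely presented by \cite{Gru78}.
\end{proof}

\begin{thm}\label{thm:criterion}
Let $G$ be a finitely presented subgroup of $\GL_d(\Z)$ and let $F$ be a non-abelian free group. Suppose that $(\lambda,\rho)\colon G\to F\times F$ is an epimorphism and that $\Eq(\lambda,\rho)$ is finitely generated. Then every finite index subgroup of $G$ contains infinitely many pairwise non-isomorphic Grothendieck subgroups.
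\end{thm}

\begin{proof}
Let $G'\leqslant G$ have finite index. Let $\varphi_n\colon F\to Q_n$ send two basis elements to the generators from Lemma~\ref{lem:Q} and the others to $1$. Put
\[
P_n=G'\cap\Eq(\varphi_n\lambda,\varphi_n\rho).
\]
By the proof of Corollary~\ref{cor:pair} and Schreier's method, a finite generating set of $P_n$ can be computed from $n$. If $n\in I$, then $P_n=G'$. If $n\notin I$, then Corollary~\ref{cor:pair} shows that $P_n$ is a Grothendieck subgroup of $G'$ which is not finitely presented; both properties pass to the intersection with $G'$.

Suppose that every $P_n$ with $n\notin I$ is isomorphic to one of finitely many such groups $K_1,\dots,K_t$. Then
\[
n\notin I\iff\text{some }K_i\text{ surjects onto }P_n.
\]
The forward implication is clear. For the converse, $K_i$ and $P_n$ have isomorphic profinite completions, and finitely generated profinite groups are Hopfian. As $K_i$ is residually finite, an epimorphism $K_i\to P_n$ is therefore an isomorphism. So $P_n$ is not finitely presented, and $n\notin I$.

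Fix finite generating sets of the $K_i$. By Hilbert's basis theorem each $K_i$ has a finite set of relations such that any tuple in $\GL_d(\Z)$ satisfying them defines a homomorphism from $K_i$. We may therefore search for an epimorphism $K_i\to P_n$ as follows. Run through tuples in $P_n$, test the finitely many relations, and look for expressions of the generators of $P_n$ in terms of the tuple. This search succeeds exactly when $n\notin I$. So the complement of $I$ is recursively enumerable, a contradiction.
\end{proof}

\subsection{A hyperbolic Coxeter group}

The following example shows in the simplest setting how an equaliser can be finitely generated.

\begin{thm}\label{thm:racg}
There is a word-hyperbolic RACG which is neither Grothendieck rigid nor profinitely rigid.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:Q}, for some $m$ the free product $F$ of $m$ groups $\langle x_i\rangle\cong C_2$ surjects onto a non-trivial $Q_n$. Choose $2m^2$ distinct powers of two $d_{ij},d'_{ij}$, for $1\leq i,j\leq m$, and a prime $p$ larger than twice each of them. Let $L_1,\dots,L_m,R_1,\dots,R_m$ be copies of $\Z/p$. Form a bipartite graph $\Gamma$ by joining $a\in L_i$ to $a+d_{ij}$ and $a+d'_{ij}$ in $R_j$.

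Each $L_i\cup R_j$ spans a connected subgraph. The shifts along a $4$-cycle would satisfy $d_1+d_3=d_2+d_4$. For powers of two this forces two consecutive shifts to agree, so that two consecutive edges coincide. Hence $\Gamma$ has no $4$-cycle, and $W_\Gamma$ is word-hyperbolic.

Let $\lambda\colon W_\Gamma\to F$ send $L_i$ to $x_i$ and kill the $R_j$, and define $\rho$ symmetrically. Then $(\lambda,\rho)$ is onto $F\times F$. Let $h(x)$ be the word length of $\lambda(x)^{-1}\rho(x)$. It changes by $\pm1$ along each edge of the Cayley graph.

Suppose that $h(x)\geq2$ and that $\lambda(x)^{-1}\rho(x)$ begins with $x_i$ and ends with $x_j$. The lower neighbours of $x$ are the $xs$ with $s\in L_i\cup R_j$. For adjacent $l\in L_i$ and $r\in R_j$, the path $xl,\ xlr,\ xr$ stays below $h(x)$. So any two lower neighbours of $x$ are joined below $h(x)$. By descending induction on the maximal height of a path, the set $\{h\leq1\}$ spans a connected subgraph. The equaliser acts on it freely with finitely many orbits, and so is finitely generated. Now apply Corollary~\ref{cor:pair}.
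\end{proof}

\section{A diversion: free quotients}\label{sec:free}

In this section $W=W_\Gamma$ is the reflection group of the $120$-cell and $\calc=\calc(\Gamma)$. We want one virtual epimorphism onto $F_2$ which stays surjective on every conjugate of every member of $\calc$. The idea, used twice, is to separate finitely many compact objects by moving them to different heights in an infinite cyclic cover. We begin with graphs.

\begin{lemma}\label{lem:graphs}
Let $D_1,\dots,D_t$ be non-abelian subgroups of a finitely generated free group $F$. There are a finite index subgroup $F'\leqslant F$ and a homomorphism $F'\to F_2$ which maps $F'\cap gD_ig^{-1}$ onto $F_2$ for all $g\in F$ and all $i$.
\end{lemma}

\begin{proof}
We may assume that each $D_i$ has rank two. By Hall's theorem \cite{Hal49}, the rose of $F$ has a finite regular cover $\Theta$ in which all elevations of the core graphs of the $D_i$ embed. These elevations are finitely many connected subgraphs, each of rank at least two. Choose an epimorphism $\pi_1\Theta\to\Z$ which is non-trivial on each of them, and let $\Theta_\infty$ be the associated cyclic cover.

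The preimage in $\Theta_\infty$ of each elevation has finitely many components. Every such component $Y$ contains a cycle and is preserved by an infinite group of deck transformations. So $Y$ contains a finite connected subgraph $Y'$ of rank two. After translating each $Y'$ inside $Y$, we may assume that the graphs $Y'$ are pairwise disjoint. Their union then embeds in a finite cyclic cover $\Theta'$ of $\Theta$.

In each $Y'$ choose a spanning tree, and send the two remaining edges to the two petals of the rose of $F_2$. Collapse all other edges of $\Theta'$. The resulting homomorphism on $F'=\pi_1\Theta'$ is onto on each $\pi_1Y'$. Every $F'\cap gD_ig^{-1}$ contains an $F'$-conjugate of one of these groups.
\end{proof}

Each $C\in\calc$ is a non-elementary convex cocompact group. The three vectors defining its generators span a $k$-rational subspace of signature $(2,1)$, so $C$ preserves a plane $\Pi_C\subset\HH^4$. Fix an element $c_C\in C$ of infinite order.

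\begin{lemma}\label{lem:transverse}
There are $k$-rational hyperplanes $\Sigma_C$ and elements $x_C\in C$ of infinite order, for $C\in\calc$, with the following properties.
\begin{enumerate}
\item $\Sigma_C$ crosses the axis of $c_C$ transversely.
\item Let $\mathcal S$ be the family of all $W$-translates of the hyperplanes $\Sigma_C$ and of the axes of the elements $c_C$. Then no non-trivial power of any $x_C$ stabilises a member of $\mathcal S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $C\in\calc$, the orthogonal complement of $\Pi_C$ is an anisotropic binary quadratic space over $k$. It remains anisotropic at infinitely many primes, and we choose one such prime $\mathfrak p_C$, using different primes for different $C$. Over $k_{\mathfrak p_C}$ the binary form omits a square class, whereas $q$ represents every square class. By weak approximation, the vectors $v\in k^5$ for which $q(v)$ is represented by none of these binary forms are dense in $\mathbb R^5$. For such a vector, no $W$-translate of $v^\perp$ contains any of the planes $\Pi_C$. Condition (1) is open, so we can choose the hyperplanes $\Sigma_C$ of this form.

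Each member of $\mathcal S$ now contains at most one geodesic of $\Pi_C$. The family $\mathcal S$ is locally finite, and $C$ acts cocompactly on the convex hull of its limit set. So only finitely many $C$-orbits of axes of elements of $C$ lie in members of $\mathcal S$. There are infinitely many such orbits in all, and we choose $x_C$ with its axis in one of the others. An element of infinite order which stabilises a member of $\mathcal S$ has its axis in that member, so (2) holds.
\end{proof}

\begin{prop}\label{prop:free}
There are a torsion-free finite index subgroup $G\leqslant W$ and a homomorphism $\mu\colon G\to F_2$ such that $\mu(G\cap wCw^{-1})=F_2$ for all $w\in W$ and $C\in\calc$.
\end{prop}

\begin{proof}
\emph{Step 1: a first cover.} Co-orient $\Sigma_C$, and let $H_C\leqslant W$ be the stabiliser of the co-oriented hyperplane. The elements $g\notin H_C$ for which $g\Sigma_C$ meets $\Sigma_C$ lie in finitely many double cosets $H_CgH_C$. The elements $g$ for which $g\Sigma_C$ crosses the axis of $c_C$ with sign opposite to that of $\Sigma_C$ lie in finitely many double cosets $\langle c_C\rangle gH_C$, none of which is $\langle c_C\rangle H_C$. By Theorem~\ref{thm:sep}, every sufficiently deep finite index normal subgroup $G_1\trianglelefteq W$ is torsion-free and avoids all these double cosets.

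In $M=G_1\backslash\HH^4$ the image of $\Sigma_C$ is then an embedded two-sided closed hypersurface. It has non-zero intersection number with the closed geodesic covered by the axis of $c_C$. As $G_1$ is normal, the same holds for every $W$-translate of this pair.

Apply Theorem~\ref{thm:HW} to each $x_C$ and the stabilisers of the members of $\mathcal S$, and take $G_1$ inside the domains of the resulting homomorphisms. A generic integral combination of their $W$-conjugates is a homomorphism $\phi\colon G_1\to\Z$ with two properties. It kills the stabiliser in $G_1$ of every member of $\mathcal S$, and it is non-trivial on every $G_1\cap\langle wx_Cw^{-1}\rangle$.

To summarise, each group $D=G_1\cap wCw^{-1}$ contains elements $\gamma$ and $\xi$, and $M$ contains an embedded two-sided closed hypersurface $S$, such that
\[
S\cdot\gamma\neq0,\qquad\phi(\pi_1S)=0,\qquad\phi(\gamma)=0,\qquad\phi(\xi)\neq0 .
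\]

\emph{Step 2: non-abelian images.} Let $M_\infty\to M$ be the cover corresponding to $\ker\phi$. The element $\gamma$ is represented by a loop in $M_\infty$, and $S$ lifts to closed hypersurfaces. One of these lifts has non-zero intersection number with the loop. Translating this pair by $\xi^n$ gives another pair with non-zero intersection number, whose loop represents $\xi^n\gamma\xi^{-n}\in D$. For large $n$ the translate misses any given compact set.

The groups $D$ fall into finitely many $G_1$-conjugacy classes, and $\phi(D)\neq0$. So they fall into finitely many $\ker\phi$-conjugacy classes. For a representative of each class choose two pairs as above, in such a way that all the chosen pairs are disjoint from one another. Their union embeds in a finite cyclic cover of $M$, with fundamental group $G_2\geqslant\ker\phi$.

The chosen hypersurfaces are disjoint and two-sided. They define a homomorphism $\mu_1$ from $G_2$ to the free group $F$ with one generator for each of them. In the abelianisation of $F$, the two loops chosen for a class map to non-zero multiples of different generators. Hence $\mu_1(G_2\cap wCw^{-1})$ is non-abelian for all $w$ and $C$.

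\emph{Step 3: surjective images.} The groups $\mu_1(G_2\cap wCw^{-1})$ fall into finitely many conjugacy classes in $F$. Lemma~\ref{lem:graphs} provides $F'\leqslant F$ and $F'\to F_2$. Put $G=\mu_1^{-1}(F')$ and let $\mu$ be the composite.
\end{proof}

\section{Finite generation of equalisers}\label{sec:morse}

In this section $\Gamma$ is any finite simplicial graph, with vertex set $V$.

\begin{defn}\label{def:seeds}
Let $V=R_1\sqcup R_2\sqcup R_3\sqcup Z$ be a partition with no edge between $R_i$ and $R_j$ for $i\neq j$. We call it a \emph{spreading colouring} if, for each $j$, the set $R_j\cup Z$ can be listed so that the first vertex lies in $R_j$ and each later vertex $s$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $s\in Z$, and $s$ is adjacent to an earlier vertex of $R_j$.
\item[(b)] $s$ is adjacent to all three vertices of a wide triple consisting of earlier vertices of $Z$.
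\end{enumerate}
\end{defn}

\begin{prop}\label{prop:morse}
Suppose that $\Gamma$ has a spreading colouring and that some wide triple lies in $Z$. Let $G\leqslant W_\Gamma$ have finite index, and let $\mu\colon G\to F_2$ satisfy $\mu(G\cap wCw^{-1})=F_2$ for all $w\in W_\Gamma$ and $C\in\calc(\Gamma)$. Then some finite index subgroup $G_0\leqslant G$ has an epimorphism onto $F_0\times F_0$, with $F_0$ non-abelian free, whose equaliser is finitely generated.
\end{prop}

\begin{proof}
Let $F=\langle x_1\rangle*\langle x_2\rangle*\langle x_3\rangle$ be a free product of groups of order two. Let $T$ be its Cayley tree, with edges of length one coloured $1,2,3$. Define $\rho\colon W_\Gamma\to F$ by sending $R_j$ to $x_j$ and killing $Z$. Let $X$ be the Cayley graph of $W_\Gamma$.

\emph{Step 1: a slowly varying map to $T$.} Let $y_1,y_2$ be a basis of $F_2$. Extend $\mu$ to a function on $W_\Gamma$ with $\mu(gx)=\mu(g)\mu(x)$ for $g\in G$. As $G$ has finite index, there is a constant $c$ with the following properties, where distance in $F_2$ is measured in the word metric.
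\begin{itemize}
\item The function $\mu$ changes by at most $c$ along each edge of $X$.
\item Let $x\in W_\Gamma$, $C\in\calc(\Gamma)$ and $y\in\{y_1^{\pm1},y_2^{\pm1}\}$. Then some path in the generators of $C$ leads from $x$ to a vertex $x'$ with $\mu(x')=\mu(x)y$, and along it $\mu$ stays within $c$ of $\mu(x)$.
\end{itemize}
The second property holds because $\mu(G\cap xCx^{-1})=F_2$; by equivariance only finitely many $x$ have to be considered.

Choose an integer $\ell$ such that $\eta=c/\ell$ satisfies $8|V|\eta\leq1$. Subdivide each edge of $T$ into $\ell$ equal parts, and let $\mathcal E$ be the set of oriented edges of the subdivided tree. Let $F_2$ act on $\mathcal E$ on the right as follows. The generator $y_1$ cyclically permutes the edges with a given origin, in the order of their colours at vertices of valence three. The generator $y_2$ reverses each edge. This action is transitive. It commutes with the left action of $F$, which is free and has finitely many orbits.

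Fix $e_0\in\mathcal E$ with origin $1$. The set $F'=\{y\in F_2\mid e_0y\in Fe_0\}$ is a finite index subgroup, and the rule $e_0y=\psi(y)e_0$ defines an epimorphism $\psi\colon F'\to F$. Put $G'=\mu^{-1}(F')\cap G$ and $\lambda=\psi\mu\colon G'\to F$. For $x\in W_\Gamma$ let $f(x)\in T$ be the origin of $e_0\mu(x)$. Then $f(gx)=\lambda(g)f(x)$ for $g\in G'$, and $f$ changes by at most $\eta$ along each edge of $X$.

\emph{Step 2: the height function.} Put $h(x)=d_T(f(x),\rho(x))$. When $h(x)\geq3$, let $j(x)$ be the colour of the edge of $T$ at $\rho(x)$ which points towards $f(x)$. For such $x$ the following hold.
\begin{enumerate}
\item If $z\in Z$, then $|h(xz)-h(x)|\leq\eta$, and $j(xz)=j(x)$ when both are defined.
\item If $r\in R_{j(x)}$, then $h(xr)\leq h(x)-1+\eta$. If $r$ has any other colour, then $h(xr)>h(x)$.
\item If $C$ is generated by a wide triple in $Z$, then some path in the generators of $C$ leads from $x$ to a vertex of height at most $h(x)-2$, and along it $h\leq h(x)+\eta$.
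\end{enumerate}
The first two are immediate. For (3), note that $\rho$ is constant on $xC$. Choose a word in $y_1,y_2$ which moves the origin of $e_0\mu(x)$ monotonically a distance two towards $\rho(x)$, and follow it letter by letter using the second property of $c$.

Let $X_n$ be the subgraph of $X$ spanned by the vertices of height at most $n$.

\begin{claim}
For $n\geq10$, two vertices of $X_{n-1/2}$ which are joined in $X_n$ are joined in $X_{n-1/2}$.
\end{claim}

Let $r_j$ be the first vertex in the list for colour $j$. To each $x$ with $h(x)\leq n+\frac14$ we assign a component $\kappa(x)$ of $X_{n-1/2}$. If $x\in X_{n-1/2}$, it is the component containing $x$. Otherwise it is the component containing $xr_{j(x)}$, which lies in $X_{n-1/2}$ by (2).

Fix $j$, and let $s_0=r_j,s_1,s_2,\ldots$ be the list for this colour. We prove by induction on $i$ that
\begin{equation}\tag{$*$}
\kappa(xs_i)=\kappa(x)\quad\text{if }j(x)=j\text{ and }n-2\leq h(x)\leq n+\tfrac14-2(i+1)\eta .
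\end{equation}
If $h(x)\leq n-1$, then $x$ and $xs_i$ are adjacent in $X_{n-1/2}$ and there is nothing to prove. So assume $h(x)>n-1$. The case $i=0$ holds by the definition of $\kappa$. Let $i>0$ and write $s=s_i$.

\emph{Case (a).} Let $r\in R_j$ be an earlier neighbour of $s\in Z$. By (1) and induction, $\kappa(x)=\kappa(xr)$ and $\kappa(xs)=\kappa(xsr)$. The vertices $xr$ and $xsr=xrs$ are adjacent, and both lie in $X_{n-1/2}$ by (2). So $\kappa(x)=\kappa(xs)$.

\emph{Case (b).} Let $C$ be generated by a wide triple of earlier neighbours of $s$ in $Z$. Take a path $x=v_0,v_1,\dots,v_p$ as in (3), stopped at its first vertex of height at most $n-1$. All its vertices satisfy
\[
j(v_t)=j\quad\text{and}\quad n-1-\eta\leq h(v_t)\leq h(x)+\eta .
\]
So $\kappa(x)=\kappa(v_p)$ by induction. Next, $v_p$ and $v_ps$ are adjacent in $X_{n-1/2}$, so $\kappa(v_p)=\kappa(v_ps)$. Finally, $s$ commutes with $C$, so $v_0s,\dots,v_ps$ is again a path in the generators of $C$. If $s\in R_j$, this path lies in $X_{n-1/2}$ by (2). If $s\in Z$, its vertices have heights between $n-2$ and $h(x)+2\eta$ and satisfy $j(v_ts)=j$, so the induction hypothesis applies to its edges. In either case $\kappa(v_ps)=\kappa(xs)$. This proves $(*)$.

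Now let $\{x,xs\}$ be an edge of $X_n$ with $h(xs)\leq h(x)$. If $x\in X_{n-1/2}$, then $\kappa(xs)=\kappa(x)$ trivially. Otherwise $s\in R_{j(x)}\cup Z$ by (2), and $(*)$ applies because $2|V|\eta\leq\frac14$. So $\kappa$ is constant along paths in $X_n$, which proves the claim.

\emph{Step 3: conclusion.} Any two vertices of $X_{10}$ are joined in $X_n$ for some integer $n$. Applying the claim repeatedly shows that $X_{10}$ is connected. The equaliser $E$ of $\lambda$ and $\rho|_{G'}$ preserves $h$, so it acts freely on $X_{10}$.

This action has finitely many orbits. Indeed, write $x=gt$ with $g\in G'$ and $t$ in a finite transversal. A bound on $h(x)$ bounds the length of $\lambda(g)^{-1}\rho(g)$, and this element determines the coset $Eg$. Hence $E$ is finitely generated.

Let $C$ be generated by a wide triple in $Z$. Then $\rho(C)=1$ and $\lambda(G'\cap C)=F$, so the image of $(\lambda,\rho)$ is $F\times\rho(G')$. Choose a free subgroup $F_0$ of finite index in $\rho(G')$, and let $G_0\leqslant G'$ be the preimage of $F_0\times F_0$. The equaliser in $G_0$ has finite index in $E$, so it is finitely generated.
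\end{proof}

\section{The $120$-cell}\label{sec:120}

Let $\Gamma$ be the $1$-skeleton of the $600$-cell, inscribed in the unit sphere of $\mathbb R^4$. We recall its standard description in layers around a pole $o^+$. Let $v$, $uv$ and $f$ run over the vertices, edges and faces of an icosahedron. The vertices of $\Gamma$ are
\[
o^+,\quad a_v^+,\quad b_f^+,\quad c_v^+,\quad e_{uv},\quad c_v^-,\quad b_f^-,\quad a_v^-,\quad o^- ,
\]
at angles $0^\circ$, $36^\circ$, $60^\circ$, $72^\circ$, $90^\circ$, $108^\circ$, $120^\circ$, $144^\circ$, $180^\circ$ from $o^+$. Each lies in the direction of its label. For either choice of sign the edges are as follows.
\begin{itemize}
\item $o^\pm$ is joined to every $a_v^\pm$, and $a_v^\pm$ is joined to $c_v^\pm$. Also $c_v^+$ is joined to $c_v^-$.
\item $a_u^\pm$ and $a_v^\pm$ are joined if $uv$ is an edge.
\item $b_f^\pm$ and $b_g^\pm$ are joined if $f$ and $g$ share an edge.
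\item $b_f^\pm$ is joined to $a_v^\pm$ and $c_v^\pm$ for $v\in f$.
\item $e_{uv}$ is joined to $c_u^\pm$, $c_v^\pm$, and to $b_f^\pm$ for $f\supset uv$.
\item $e_{uv}$ and $e_{uw}$ are joined if $uvw$ is a face.
\end{itemize}

Fix a face $f_0$ with vertex set $\sP$. Let $\sQ$ consist of the third vertices of the three faces adjacent to $f_0$; no two of these are adjacent. The sets $\pm\sP$ and $\pm\sQ$ partition the vertices of the icosahedron. Call the three faces adjacent to $-f_0$ \emph{exceptional}. The twelve faces which are neither equal nor adjacent to $\pm f_0$ are \emph{ordinary}. An ordinary face has one vertex in $\sQ$ and one in $-\sQ$. An exceptional face is adjacent to $-f_0$ and to two ordinary faces. Put
\begin{align*}
R_1&=\{o^+,\ b^+_{f_0}\}\cup\{a_v^+\mid v\in\sQ\},\\
R_2&=\{b^-_{f_0},\ o^-\}\cup\{b_f^-\mid f\text{ adjacent to }f_0\},\\
R_3&=\{b^-_{-f_0},\ b^+_{-f_0}\}\cup\{c_v^-\mid v\in-\sP\},
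\end{align*}
and let $Z$ consist of the remaining $105$ vertices.

\begin{prop}\label{prop:colouring}
The partition $R_1\sqcup R_2\sqcup R_3\sqcup Z$ is a spreading colouring.
\end{prop}

\begin{proof}
We first show that a symmetry permutes the colours cyclically. The vertices
\[
o^+,\quad b^+_{f_0},\quad b^-_{f_0},\quad o^-,\quad b^-_{-f_0},\quad b^+_{-f_0}
\]
form a regular hexagon, in this order. The product of the reflections in the roots $o^+$ and $b^+_{f_0}$ is a symmetry of $\Gamma$ rotating this hexagon through $120^\circ$. Let $\tau$ be this rotation or its inverse, chosen so that $\tau o^+=b^-_{f_0}=b^+_{f_0}-o^+$. Then $\tau^{-1}o^+=-b^+_{f_0}$.

For $v\in\sQ$, the vertex $a_v^+$ makes an angle of $36^\circ$ with $o^+$ and of $60^\circ$ with $b^+_{f_0}$. Hence
\[
\langle\tau a_v^+,o^+\rangle=-\tfrac12,\qquad
\langle\tau^2a_v^+,o^+\rangle=\tfrac12-\cos36^\circ=\cos108^\circ .
\]
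So the $\tau a_v^+$ are the three neighbours of $b^-_{f_0}$ in the layer $b^-$, and the $\tau^2a_v^+$ are the three neighbours of $b^-_{-f_0}$ in the layer $c^-$. Thus $\tau R_1=R_2$ and $\tau^2R_1=R_3$.

The layers which meet $R_1$ are not adjacent to those which meet $R_2$. By symmetry, no edge joins two different colours. It remains to list $R_1\cup Z$. We shall use that any four vertices of an induced pentagon contain a wide triple.

\begin{enumerate}
\item Begin with $o^+$. Add $a_v^+$ for $v\notin\sQ$ by (a). For $v\in\sQ$, five of these form a pentagon of neighbours of $a_v^+$, which is therefore added by (b).

\item By (a), add $b_f^+$ for the fifteen faces $f$ which meet $\sQ$. Three of these are pairwise non-adjacent neighbours of $b^+_{f_0}$, which we add by (b). Let $f$ be exceptional, with ordinary neighbours $g$ and $g'$, and let $v$ be the vertex of $f$ which lies in $g$ but not in $g'$. Then $v\in-\sP$, and we add $b_f^+$ using the wide triple $\{b_g^+,b_{g'}^+,a_v^+\}$.

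\item Each vertex $v$ lies in at most one of $\pm f_0$. So at least four vertices of the pentagon $\{b_f^+\mid v\in f\}$ are listed vertices of $Z$, and we add every $c_v^+$.

\item By (a), add $e_{uv}$ for the edges of $f_0$. If $uvw$ is a face and $e_{uw}$ is listed, add $e_{uv}$ using $\{c_u^+,c_v^+,e_{uw}\}$. This reaches the whole equator.

\item Add $c_v^-$ for $v\notin-\sP$, using the pentagon of the vertices $e_{uv}$.

\item Let $f=uvw$ be ordinary, with $u\in\sQ$ and $v\in-\sQ$. Add $b_f^-$ using $\{c_u^-,c_v^-,e_{uw}\}$. Then let $f$ be exceptional, with ordinary neighbours $g$ and $g'$, and let $uv$ be the edge it shares with $-f_0$. Add $b_f^-$ using $\{b_g^-,b_{g'}^-,e_{uv}\}$.

\item If $v\notin\sP$, then at least four of the five faces at $v$ are ordinary or exceptional. So we add $a_v^-$ using the pentagon $\{b_f^-\mid v\in f\}$. If $v\in\sP$, let $u$ and $u'$ be its two neighbours in $\sQ$, and add $a_v^-$ using $\{a_u^-,a_{u'}^-,c_v^-\}$.
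\end{enumerate}
The vertices which have not been listed are exactly those of $R_2\cup R_3$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $W<\Isom(\HH^4)$ be the reflection group of the compact right-angled $120$-cell. Then $W$ has a torsion-free subgroup $G$ of finite index such that every finite index subgroup of $G$ contains infinitely many pairwise non-isomorphic Grothendieck subgroups.
\end{thm}

\begin{proof}
Propositions~\ref{prop:free} and~\ref{prop:colouring} supply the hypotheses of Proposition~\ref{prop:morse}. So some torsion-free finite index subgroup $G\leqslant W$ maps onto a product $F_0\times F_0$ of non-abelian free groups with finitely generated equaliser. The group $G$ is finitely presented and linear over $\Z$, so Theorem~\ref{thm:criterion} applies.
\end{proof}

\end{document}
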